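\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\Om}{\Omega}
\newcommand{\pom}{{\partial\Omega}}
\newcommand{\eps}{\epsilon}
\newcommand{\tG}{\widetilde G}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\allowdisplaybreaks

\title[Monge-Amp\`ere equation with random point masses]
{A uniform estimate for the complex Monge-Amp\`ere equation with random point masses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 32W20; Secondary: 32U35, 60D05.}
\keywords{Complex Monge-Amp\`ere equation; pluricomplex Green function; uniform estimate.}

\begin{document}

\begin{abstract}
We replace the right-hand side of the complex Monge-Amp\`ere equation by $N$
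independent random point masses. For data in $L^p$, $p>1$, and for a large class
of singular measures, we prove that the resulting Green function equals the
solution, plus logarithmic poles, plus an error which is uniformly
$O(N^{-1/2n}\log N)$. For smooth data we find the sharp exponent of convergence
in $L^1$. We deduce a quantitative form of Zakharyuta's conjecture, and
asymptotically optimal Seshadri constants for every K\"ahler class.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\mathbb C^n$ be a bounded strictly pseudoconvex domain with
smooth boundary, and let $\mu$ be a probability measure on $\Om$. We consider
plurisubharmonic (psh) solutions of
\begin{equation}\label{MA}
\begin{cases}
(dd^cu)^n=\mu &\text{in }\Om,\\
u=\varphi &\text{on }\pom,
\end{cases}
\end{equation}
where $dd^c=\frac{i}{\pi}\partial\bar\partial$, so that $(dd^c\log|z|)^n=\delta_0$.

For smooth data with positive density the solution is smooth \cite{CKNS}. When
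$\mu=f\,dV$ with $f\in L^p$, $p>1$, it is bounded by Ko\l{}odziej's theorem
\cite{K98}, and it is H\"older continuous if $\varphi\in C^{1,1}$
\cite{GKZ,Ch}. Wang, Wang and Zhou \cite{WWZ} recovered these estimates and the
stability of solutions by an iteration on the measure of level sets.

All these estimates require $\mu$ to be spread out. The real Monge-Amp\`ere
equation needs no such restriction. Aleksandrov \cite{A} solved it by
approximating $\mu$ with point masses, and the approximate solutions converge
uniformly. The complex counterparts of his polyhedra are Lelong's multipole
Green functions \cite{L}. Given distinct points $x_1,\dots,x_N\in\Om$, let
$G_N$ be the upper envelope of the psh functions $v$ such that
\[
\limsup_{z\to\zeta}v(z)\le\varphi(\zeta)\ \ (\zeta\in\pom),\qquad
v\le N^{-1/n}\log|z-x_i|+O(1)\ \text{ near each }x_i .
\]
It has boundary values $\varphi$ and solves
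\[
(dd^cG_N)^n=\mu_N:=\frac1N\sum_{i=1}^N\delta_{x_i}.
\]
For $n\ge2$ Aleksandrov's theorem has no direct analogue. Even if $\mu$ has
bounded density and the poles form a regular grid, $G_N$ need not converge to
$u$; see Remark 4.1. In this paper we show that a uniform estimate does hold,
with an explicit rate, when the poles are random.

Write $d_\Om(z)=\operatorname{dist}(z,\pom)$ and $\Om_r=\{d_\Om>r\}$. We assume
that for some $\alpha\in(0,1)$ and $K>0$,
\begin{equation}\label{H}
\|u\|_{C^\alpha(\bar\Om)}\le K,\qquad
\mu(\Om\setminus\Om_r)\le Kr^\alpha\quad\text{for all }r>0.
\end{equation}
By the results above and H\"older's inequality, \eqref{H} holds when
$\varphi\in C^{1,1}$ and $\mu$ has an $L^p$ density, $p>1$. It also holds for
many singular measures. Put $d_N(z)=\min_i|z-x_i|$.

\begin{theo}\label{main}
Let $u$ be a solution of \eqref{MA} satisfying \eqref{H}, and let
$x_1,\dots,x_N$, $N\ge2$, be independent random points with law $\mu$. For every
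$A>0$ there is a constant $C$, depending only on $\Om,\alpha,K,A$, such that with
probability at least $1-CN^{-A}$,
\begin{equation}\label{est}
\sup_\Om\big|G_N-u-N^{-\frac1n}\log d_N\big|\le CN^{-\frac1{2n}}\log N .
\end{equation}
\end{theo}

For a density, $N^{-1/2n}$ is the mean spacing of the poles. So the convergence
is of first order, up to a logarithm, and the order does not depend on $p$ or
$\alpha$. For $n=1$ the exponent is optimal, by the central limit theorem. For
$n\ge2$ we do not know the optimal exponent in \eqref{est}.

Zakharyuta conjectured, in connection with Kolmogorov's problem on the entropy
of classes of holomorphic functions, that relative extremal functions can be
approximated by multipole Green functions. This was proved by Nivoche \cite{N};
see also Poletsky \cite{P}. These theorems construct suitable poles and give no
rate. In the H\"older case we obtain one, with equal weights.

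\begin{cor}\label{zak}
Let $E\subset\Om$ be a compact set whose relative extremal function $u_E$ is
H\"older continuous on $\bar\Om$, and let $c=\int_\Om(dd^cu_E)^n>0$. For all large
$N$ there are $N$ points of $E$ such that the Green function $g$ with these
poles, weights $(c/N)^{1/n}$ and zero boundary values satisfies
\[
\sup_\Om\big|g-u_E-(c/N)^{\frac1n}\log d_N\big|\le CN^{-\frac1{2n}}\log N .
\]
\end{cor}

Next we determine the exponent of convergence in $L^1$ for the smooth solutions
of \cite{CKNS}. It corresponds to second order in the spacing.

\begin{theo}\label{sharp}
Assume in addition that $n\ge2$, $u\in C^\infty(\bar\Om)$ and $dd^cu>0$ on
$\bar\Om$. Then for every $\kappa>0$ there are $c,C>0$ such that, for all large $N$,
\[
cN^{-\frac1n}\le \bE\,\|G_N-u\|_{L^1(\Om)}\le CN^{-\frac1n+\kappa}.
\]
\end{theo}

Finally let $(X,\omega)$ be a compact K\"ahler manifold and $V=\int_X\omega^n$.
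Let $\pi$ be the blow-up of $x_1,\dots,x_N\in X$, with exceptional divisors
$E_i$. The Seshadri constant $s(\omega;x_1,\dots,x_N)$ is the largest $\lambda$
for which $\pi^*[\omega]-\lambda\sum[E_i]$ is nef. It is at most $(V/N)^{1/n}$.

\begin{theo}\label{kahler}
Let $u$ be a H\"older continuous $\omega$-psh function, and let $x_1,\dots,x_N$ be
independent with law $V^{-1}(\omega+dd^cu)^n$. For every $A>0$ there is $C>0$
such that, with probability at least $1-CN^{-A}$, some $\omega$-psh function $W$
satisfies
\[
\sup_X|W-u-\lambda\log d_N|\le CN^{-\frac1{2n}}\log N,
\]
where $d_N$ is the Riemannian distance to the points and
\[
\big(1-CN^{-\frac1{2n}}\log N\big)(V/N)^{\frac1n}\le\lambda\le (V/N)^{\frac1n}.
\]
In particular $s(\omega;x_1,\dots,x_N)\ge\lambda$.
\end{theo}

For ample line bundles, asymptotic optimality at very general points is due to
K\"uchle \cite{Ku}, and the recent preprints \cite{O1,O2} give equality for large
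$N$. What Theorem \ref{kahler} adds is the case of transcendental classes and
the control of the potential.

Random points have been used before to solve Monge-Amp\`ere equations. Berman
\cite{Be} constructs solutions on polarized manifolds as $L^1$ limits of
integrals of determinants. Kalinin, Lupercio, Serrano and Shkolnikov
\cite{KLSS} approximate the real equation in the plane by a tropical
construction through random points.

The proof of Theorem \ref{main} is an iteration on level sets, as in
\cite{K98,WWZ}. The usual iteration needs a bound for the right-hand side on
small sets, which $\mu_N$ does not satisfy. We use instead that removing one
pole changes $G_N$ very little away from that pole, and that the remaining
function is independent of the removed point. This ``leave-one-out'' idea is
borrowed from statistical learning theory \cite{BE}. It shows that $\mu_N$ and
$\mu$ charge the level sets alike, up to a shift of the level by
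$O(N^{-1/n}\log N)$. The comparison principle then gives geometric decay. This
leaves an error which is a very small psh function, and we remove it by a
translation argument of the type introduced by Walsh \cite{W}. Theorem
\ref{sharp} uses in addition the Aubin--Nitsche duality argument of numerical
analysis, and Theorem \ref{kahler} uses Richberg's gluing \cite{R}.

Section 2 contains the properties of $\mu$ and $G_N$ that we need. The iteration
is carried out in Section 3. Theorem \ref{main} and Corollary \ref{zak} are
proved in Section 4, Theorem \ref{sharp} in Section 5, and Theorem \ref{kahler}
in Section 6.

\section{The measure and the Green function}

In Sections 2--5 we assume \eqref{H}. After subtracting a constant and changing
coordinates we may suppose that $u\le0$, $0\in\Om$ and
$\operatorname{diam}\Om\le1$. We may also suppose that $N$ is large. Put
\[
\nu=N^{-\frac1n},\qquad \eps=N^{-\frac1{2n}}\log N,\qquad G=G_N .
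\]
Fix a smooth psh defining function $\varrho$ of $\Om$, so that $-\varrho$ is
comparable to $d_\Om$. We use the following standard facts.

(i) \emph{Comparison principle} \cite{BT}. If $v,w$ are bounded and psh, and
$\liminf(v-w)\ge0$ at $\pom$, then
$\int_{\{v<w\}}(dd^cw)^n\le\int_{\{v<w\}}(dd^cv)^n$.

(ii) \emph{Chern--Levine--Nirenberg inequality} \cite[Chapter III]{D}. For psh
functions $v,u_1,\dots,u_n$ on $B=B(x,r)$, with the $u_j$ bounded,
\[
\int_{B(x,r/2)}|v|\,dd^cu_1\wedge\dots\wedge dd^cu_n
\le Cr^{-2n}\|v\|_{L^1(B)}\prod_j\|u_j\|_{L^\infty(B)} .
\]

(iii) Let $\mathcal B$ be the class of bounded psh functions with zero boundary
values. If $0\le\lambda\le(dd^cv)^n$ with $v\in\mathcal B$, then
$\lambda=(dd^c\psi)^n$ for some $\psi\in\mathcal B$ \cite{K95}. Moreover
$\int_\Om|\psi|^ndV\le C\int_\Om(dd^c\psi)^n$ \cite{B}.

(iv) If $v$ is psh and $v=\nu\log|z-x|+O(1)$ near $x$, then $(dd^cv)^n$ has mass
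$\nu^n$ at $x$. It is the weak limit of $(dd^cv_k)^n$ for any bounded psh $v_k$
decreasing to $v$ \cite[Chapter III]{D}.

\begin{lem}\label{error}
Let $v,w$ be bounded psh functions with $D=\{v<w\}\Subset\Om$. Then there is a psh
function $\psi\le0$ such that
\[
v\ge w+\psi,\qquad \|\psi\|_{L^1(\Om)}\le C\Big(\int_D(dd^cv)^n\Big)^{1/n}.
\]
\end{lem}

\begin{proof}
Let $\lambda=1_D(dd^cv)^n$. For large $\Lambda$, the function
$\max(v-\sup v-1,\Lambda\varrho)$ lies in $\mathcal B$ and its Monge-Amp\`ere measure
dominates $\lambda$. Take $\psi$ from (iii). For $\tau>0$ the set
$D'=\{v<w+\psi+\tau(|z|^2-1)\}$ is contained in $D$, and (i) gives
$\lambda(D')+c\tau^n|D'|\le\lambda(D')$. Hence $|D'|=0$. Letting $\tau\to0$, we get
$v\ge w+\psi$ almost everywhere, and so everywhere.
\end{proof}

For a psh function $v$ and $0<\rho<1$, put
\[
\xi_\rho(v,x)=\sup\{v(y):y\in\Om,\ |y-x|\le\rho\}-v(x).
\]
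The next lemma is a variant of estimates of Dinh and Nguy\^en \cite{DN}.

\begin{lem}\label{measure}
We have $\mu(B(x,r))\le Cr^\alpha$ for all $x$ and $r$. There is also
$\gamma=\gamma(n,\alpha)\in(0,\alpha]$ such that, for every psh function $v\le0$,
\begin{equation}\label{osc}
\int_\Om\min\{1,\xi_\rho(v,x)\}\,d\mu(x)\le C(1+\|v\|_{L^1})\rho^\gamma .
\end{equation}
\end{lem}

\begin{proof}
If $B(x,2r)\subset\Om$, then (ii) applied to $u-u(x)$ gives
$\mu(B(x,r))\le Cr^{n\alpha}$. Otherwise $B(x,r)$ does not meet $\Om_{3r}$, and we
use \eqref{H}.

In \eqref{osc} we may assume that $\|v\|_{L^1}\le1$ and that $\rho$ is small. Let
$r,\tau$ be parameters with $\sqrt\rho,\tau<r/8$. We write $a$ for constants
depending only on $n$. By (ii), $\int_{\Om_r}|v|\,d\mu\le Cr^{-2n}$. So with
$M=r^{-2n-1}$, the set where $v<-M$ or $d_\Om\le r$ has measure at most $Cr^\alpha$.
Put
\[
v_0=\max(v,-M)+M,\qquad v_1(z)=\sup_{|\zeta|\le\rho}v_0(z+\zeta).
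\]
These functions are psh on $\Om_{r/8}$, with values in $[0,M]$. Let $\chi$ be a
cutoff function supported in $\Om_{r/2}$ and equal to $1$ on $\Om_r$, with
$|D^j\chi|\le Cr^{-j}$ for $j\le2$. The left side of \eqref{osc} is at most
$Cr^\alpha+\int\chi(v_1-v_0)\,d\mu$.

Write $\chi=\chi_1-\chi_2$, where $\chi_2=Cr^{-2}|z|^2$ and $\chi_1$ is psh. For $j=0,1$,
\[
2\chi v_j=(\chi_1+v_j)^2-\chi_1^2-(\chi_2+v_j)^2+\chi_2^2 .
\]
Hence $\chi v_j$ is a difference of psh functions bounded by $Cr^{-a}$. Let $u_\tau$
be the mollification of $u$ at scale $\tau$, and let
$T=\sum_k(dd^cu)^k\wedge(dd^cu_\tau)^{n-1-k}$. Integrating by parts and using (ii),
\[
\Big|\int\chi v_j\big(\mu-(dd^cu_\tau)^n\big)\Big|
=\Big|\int(u-u_\tau)\,dd^c(\chi v_j)\wedge T\Big|\le Cr^{-a}\tau^\alpha .
\]
Let $\hat v_0$ be the average of $v_0$ over balls of radius $\sqrt\rho$. The
sub-mean inequality gives $v_1\le\hat v_0+CM\sqrt\rho$. Fubini's theorem gives
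$\int\chi(\hat v_0-v_0)\,dV\le CM\sqrt\rho/r$. Since
$(dd^cu_\tau)^n\le C\tau^{-2n}dV$, we obtain
\[
\int\chi(v_1-v_0)\,d\mu\le Cr^{-a}\big(\tau^\alpha+\tau^{-2n}\sqrt\rho\big).
\]
Now take $\tau=\rho^{1/8n}$, and take for $r$ a sufficiently small power of $\rho$.
\end{proof}

We say that the poles are \emph{$r$-separated} if they lie in $\Om_{4r}$ and their
mutual distances exceed $4r$. By Lemma \ref{measure},
\begin{equation}\label{sep}
\bP(\text{the poles are not $r$-separated})\le CN^2r^\alpha .
\end{equation}

Now fix distinct poles. Every competitor in the definition of $G$ lies below the
harmonic extension of $\varphi$, and $u+\nu\sum_j\log|z-x_j|$ is a competitor. Hence
\begin{equation}\label{crude}
u+\nu\sum_j\log|z-x_j|\le G\le\min\{0,\ u+Cd_\Om^\alpha\}.
\end{equation}
Every competitor $v$ satisfies the Schwarz lemma
\begin{equation}\label{schwarz}
v(z)\le\sup_{B(x_i,r)}v+\nu\log\frac{|z-x_i|}r\qquad\text{in }B(x_i,r)\subset\Om .
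\end{equation}
It follows that $G$ is itself a competitor. Gluing by the maximum gives the
following principle.
\begin{quote}
(M) Let $U\Subset\Om$ be open, with no pole on $\partial U$. Let $v$ be psh near
$\bar U$, with $v\le\nu\log|z-x_i|+O(1)$ at each pole in $U$. If $v\le G$ on
$\partial U$, then $v\le G$ in $U$.
\end{quote}
In particular $(dd^cG)^n=0$ away from the poles, and $(dd^cG)^n=\mu_N$ by (iv).

Suppose the poles are $r$-separated. Let $\ell_j$ equal $\log|z-x_j|$ in $B(x_j,r)$
and $\max(\log|z-x_j|,Cr^{-2}\varrho)$ elsewhere. For a suitable $C$ this function is
psh, and $u+\nu\sum\ell_j$ is a competitor. Therefore
\begin{equation}\label{bdry}
G\ge u-CNr^{-2}d_\Om\qquad\text{on }\{d_N\ge r\}.
\end{equation}
So $G-u$ tends to $0$ at $\pom$.

Let $G^i$ be the envelope defined like $G$, with the same weight $\nu$, but with the
pole $x_i$ omitted. It has the corresponding properties and does not depend on
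$x_i$. Comparing competitors, we find
\begin{equation}\label{loo}
G^i+\nu\log|z-x_i|\le G\le G^i .
\end{equation}
By \eqref{crude}, the $L^2(\Om)$ norms of $G$ and $G^i$ are at most $CN$. By
\eqref{schwarz} and the compactness of psh functions, $G$ and $G^i$ are upper
semicontinuous jointly in $z$ and the distinct poles. This gives the
measurability of the random variables used below.

We next replace each point mass by a measure on a small ball. Let $0<\rho<1$ and put
\[
\eta=\nu\log\frac1\rho,\qquad B_i=\{|z-x_i|\le\rho\},\qquad
\tG=\max(G,G^1-\eta,\dots,G^N-\eta).
\]

\begin{lem}\label{sweep}
If the poles are $\rho$-separated, then $\tG$ is a bounded psh function, $\tG=G$
outside $\bigcup B_i$, and $G^i-\eta\le\tG\le G^i$ on $B_i$. Moreover
$(dd^c\tG)^n=\frac1N\sum\lambda_i$, where $\lambda_i$ is a probability measure on $B_i$
such that
\begin{equation}\label{jensen}
\int g\,d\lambda_i\ge g(x_i)\qquad\text{for every $g$ psh near $B_i$.}
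\end{equation}
\end{lem}

\begin{proof}
By \eqref{loo}, $G^i-\eta\le G$ outside $B_i$. This gives the first assertions.

In $B(x_i,2\rho)$ put $v_k=\max(G,G^i-k)$ for $k\ge\eta$, so that $v_\eta=\tG$. We have
$v_k=G$ where $|z-x_i|\ge e^{-k/\nu}$. So $(dd^cv_k)^n$ is supported in $B_i$, and its
mass is independent of $k$ by Stokes' theorem. By (iv) it converges to
$\frac1N\delta_{x_i}$ as $k\to\infty$. For smooth psh $g$,
\[
\int g\big((dd^cv_\eta)^n-(dd^cv_k)^n\big)=\int(v_\eta-v_k)\,dd^cg\wedge T\ge0,
\]
where $T=\sum_j(dd^cv_\eta)^j\wedge(dd^cv_k)^{n-1-j}$. Letting $k\to\infty$ gives
\eqref{jensen} for smooth $g$. The general case follows by decreasing approximation.
\end{proof}

\section{The iteration}

In this section we prove \eqref{est} up to an error which is small in $L^1$.

\begin{prop}\label{iter}
For every $B>0$ there is $C>0$ such that the following holds with probability at
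least $1-CN^{-B}$. There are psh functions $\psi_\pm\le0$ with
$\|\psi_\pm\|_{L^1}\le CN^{-B}$ such that
\begin{align}
G&\le u+C\eps-\psi_+ &&\text{in }\Om,\label{up}\\
G&\ge u-C\eps+\psi_- &&\text{on }\{d_N>N^{-B}\}.\label{low}
\end{align}
\end{prop}

\begin{proof}
Let $\rho=N^{-b}$, where $b\ge B$ is a large constant to be fixed at the end. Let
$\cS$ be the event that the poles are $\rho$-separated. Put
\[
\xi_i=\xi_\rho(G^i,x_i),\qquad \theta=\frac1N\sum_i\min\{1,\xi_i/\eta\},\qquad
\beta=N^2\rho^\gamma .
\]
We have $N^{-1}\le\eta\le1$ and $\|G^i\|_{L^1}\le CN$, and $x_i$ is independent of
$G^i$. So Lemma \ref{measure} and \eqref{sep} give
\begin{equation}\label{small}
\bE\,\theta\le C\beta,\qquad \bP(\cS^c)\le C\beta,\qquad
\mu\Big(\bigcup B_i\Big)\le C\beta .
\end{equation}

\emph{Step 1: the mass of a level set.} Assume $\cS$, and let $v$ be one of the
functions $v_\pm=(1\pm\eps)u$. We claim that for every $t\in\mathbb R$,
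\begin{equation}\label{key}
\int_{\{\tG<v+t\}}(dd^c\tG)^n
\le\frac1N\,\#\{i: G^i(x_i)<v(x_i)+t+3\eta\}+\theta .
\end{equation}
Indeed, \eqref{jensen} gives $\int(\sup_{B_i}G^i-G^i)\,d\lambda_i\le\xi_i$. By
Chebyshev's inequality, $G^i\ge G^i(x_i)-\eta$ outside a set of
$\lambda_i$-measure at most $\min\{1,\xi_i/\eta\}$. For large $b$ we have
$|v-v(x_i)|\le2K\rho^\alpha\le\eta$ on $B_i$. So if
$G^i(x_i)\ge v(x_i)+t+3\eta$, then on $B_i$, outside that set,
\[
\tG\ge G^i-\eta\ge v(x_i)+t+\eta\ge v+t .
\]
Summing over $i$ proves \eqref{key}.

\emph{Step 2: decay.} Define the nonincreasing functions
\begin{align*}
p(t)&=\bP\big(G^1(x_1)<v_+(x_1)-t\big)=\bE\,\mu\{G^1<v_+-t\},\\
q(t)&=\bP\big(G^1(x_1)\ge v_-(x_1)+t\big)=\bE\,\mu\{G^1\ge v_-+t\}.
\end{align*}
In each line the second equality holds because $x_1$ is independent of $G^1$. By
symmetry, the index $1$ can be replaced by any $i$.

Let $t>0$ and assume $\cS$. Since $\varphi\le0$, the sets $\{\tG<v_+-t\}$ and
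$\{\tG>v_-+t\}$ are relatively compact in $\Om$. Outside $\bigcup B_i$ we have
$\tG=G\le G^1$. By the comparison principle and \eqref{small},
\[
(1+\eps)\,\mu\{G^1<v_+-t\}-C\beta\le(1+\eps)^n\mu\{\tG<v_+-t\}
\le\int_{\{\tG<v_+-t\}}(dd^c\tG)^n .
\]
We bound the right side by \eqref{key} and take expectations. This gives
\begin{equation}\label{pdec}
(1+\eps)\,p(t)\le p(t-3\eta)+C\beta .
\end{equation}
For the other direction we apply \eqref{key} with $t+\eta$ and pass to complements.
Since $(dd^c\tG)^n$ has mass one,
\begin{align*}
\frac1N\,\#\{i:G^i(x_i)\ge v_-(x_i)+t+4\eta\}-\theta
&\le\int_{\{\tG>v_-+t\}}(dd^c\tG)^n\\
&\le(1-\eps)^n\mu\{\tG>v_-+t\}\\
&\le(1-\eps)\,\mu\{G^1\ge v_-+t\}+C\beta .
\end{align*}
Taking expectations,
\begin{equation}\label{qdec}
q(t+4\eta)\le(1-\eps)\,q(t)+C\beta .
\end{equation}
By \eqref{pdec} and \eqref{qdec}, both $p(4k\eta)$ and $q(4k\eta)$ are at most
$(1+\eps)^{1-k}+C\beta/\eps$ for every integer $k\ge1$. Choose
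$k=\lceil2\eps^{-1}\log(1/\rho)\rceil+1$ and $t_0=4(k+1)\eta$. Then
\[
p(t_0-3\eta)+q(t_0)\le CN^3\rho^\gamma,\qquad
t_0\le Cb^2\,\frac{\nu\log^2N}{\eps}=Cb^2\eps .
\]

\emph{Step 3: the error functions.} On $\cS$, consider
\[
m_-=\int_{\{\tG<v_+-t_0\}}(dd^c\tG)^n,\qquad m_+=\mu\{\tG>v_-+t_0\}.
\]
The first is bounded by the right side of \eqref{key}, with $v=v_+$ and $t=-t_0$.
The second is bounded by $\mu\{G^1\ge v_-+t_0\}+C\beta$. Both bounds have
expectation at most $CN^3\rho^\gamma$. By Markov's inequality, with probability at
least $1-CN^3\rho^{\gamma/2}$, the event $\cS$ occurs and $m_\pm\le\rho^{\gamma/2}$.
Lemma \ref{error} then gives psh functions $\psi_\pm\le0$ such that
\[
\tG\ge v_+-t_0+\psi_-,\qquad v_-+t_0\ge\tG+\psi_+,\qquad
\|\psi_\pm\|_{L^1}\le C\rho^{\gamma/2n}.
\]
Recall that $G\le\tG$, with equality on $\{d_N>\rho\}$. The proposition follows by
choosing $b$ large in terms of $B$, $n$ and $\gamma$.
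\end{proof}

\section{The uniform estimate}

The function $\psi_-$ in \eqref{low} may be very negative on thin sets. To remove it
we need a modulus of continuity for $G$, and an extremely weak one is enough.

\begin{lem}\label{cont}
Fix $a>0$, and put $r=N^{-a}$, $s=e^{-N^4}$. If $N$ is large and the poles are
$r$-separated, then
\[
G(z)\ge\Big(1+\frac1N\Big)G(z+\zeta)-\frac1N
\]
for all $|\zeta|\le s$ and all $z\in U:=\Om_{2s}\cap\{d_N>2s\}$.
\end{lem}

\begin{proof}
Denote the right side by $v(z)$. By (M) it suffices to show that $v\le G$ on
$\partial U$. On $\partial\Om_{2s}$, \eqref{crude} and \eqref{bdry} give
\[
v\le u+Cs^\alpha-\frac1N\le u-CNr^{-2}s\le G .
\]
On the sphere $|z-x_i|=2s$, \eqref{schwarz} and \eqref{crude} give
\[
G(z+\zeta)\le\nu\log\frac{3s}r,\qquad G(z)\ge\nu\log(2s)-CN\log N .
\]
Since $\nu\ge N^{-1}$, it follows that
\[
v-G\le\frac\nu N\log\frac{3s}r+CN\log N\le-\frac{N^2}2+CN\log N<0 .
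\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put
\[
a=\frac{A+2}\alpha,\qquad r=N^{-a},\qquad \sigma=r^2N^{-2},\qquad
B=2n(2a+2)+5+A .
\]
With probability at least $1-CN^{-A}$, the poles are $r$-separated and the conclusion
of Proposition \ref{iter} holds. We work on this event.

If $d_\Om(z)\le3\sigma$, then $|G(z)-u(z)|\le C/N$ by \eqref{crude} and \eqref{bdry}.

Let $z\in\Om_{3\sigma}$. The averages of $\psi_\pm$ over $B(z,\sigma)$ are at least
$-C\sigma^{-2n}N^{-B}\ge-CN^{-5}$. Averaging \eqref{up} over this ball and using the
sub-mean inequality, we get $G(z)\le u(z)+C\eps$. Thus
\begin{equation}\label{upper}
G\le u+C\eps\qquad\text{in }\Om .
\end{equation}

Suppose in addition that $d_N(z)\ge r$. The function
$M(t)=\sup_{B(z,e^t)}\psi_-$ is convex and nonpositive for $t\le1+\log\sigma$, and
$M(\log\sigma)\ge-CN^{-5}$. So its slope to the left of $\log\sigma$ is at most
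$CN^{-5}$, and therefore $M(-N^4)\ge-C/N$. Hence there is a point $z'$ with
$|z'-z|\le e^{-N^4}$ and $\psi_-(z')\ge-C/N$. By \eqref{low},
$G(z')\ge u(z)-C\eps$. Lemma \ref{cont} now gives $G(z)\ge u(z)-C\eps$. Thus
\begin{equation}\label{lower}
G\ge u-C\eps\qquad\text{on }\{d_N\ge r\}.
\end{equation}
Since $\nu\log(1/r)\le C\eps$, this proves \eqref{est} on $\{d_N\ge r\}$.

It remains to consider a ball $B(x_i,r)$. There $d_N=|z-x_i|$ and
$|u-u(x_i)|\le Kr^\alpha\le C\eps$. By \eqref{upper} and \eqref{schwarz},
\[
G\le u(x_i)+C\eps+\nu\log\frac{|z-x_i|}r .
\]
By \eqref{lower} and (M), the reverse inequality holds with $-C\eps$ in place of
$C\eps$. This proves \eqref{est}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{zak}]
The function $c^{-1/n}u_E$ vanishes on $\pom$, and its Monge-Amp\`ere measure is a
probability measure supported in $E$. So it satisfies \eqref{H}. For large $N$ the
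event in Theorem \ref{main} has positive probability. Choose poles in this event
and put $g=c^{1/n}G_N$.
\end{proof}

\noindent{\bf Remark 4.1.}
Equidistribution of the poles is not enough. Let $n\ge2$ and $\varphi=0$. Let $\mu$ be
the normalized Lebesgue measure on $Q\times Q'\Subset\Om$, where $Q\subset\mathbb C$
is a square and $Q'\subset\mathbb C^{n-1}$ is a cube. Divide $Q\times Q'$ into
$N=m^{2n}$ congruent boxes and take their centres as poles. Then $\nu=m^{-2}$, and the
first coordinates of the poles take only $m^2$ values $a_j$. Hence
\[
G_N\ge m^{-2}\sum_j\log|z_1-a_j| .
\]
So every $L^1$ limit of $G_N$ is bounded below by a constant independent of $Q'$. On
the other hand $\|u\|_{L^\infty}^n\operatorname{cap}(Q\times Q',\Om)\ge1$, and the
capacity tends to zero when $Q'$ shrinks to a point. For small $Q'$, therefore, $G_N$
does not converge to $u$, even in $L^1$.

\section{The $L^1$ estimate}

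In this section we prove Theorem \ref{sharp}. Put $h=N^{-1/2n}$, so that $\nu=h^2$.
We keep the notation $\rho=N^{-b}$, $\eta$, $\cS$, $\tG$ of Section 3, and put
$w=\tG-u$. We fix $b$ large. By \eqref{sep} and the bound $CN$ for the $L^2$ norms
of $G$ and $G^i$, we may then assume that
\begin{equation}\label{negl}
N\,\bP(\cS^c)^{1/2}\le C\nu,\qquad
\int_{\bigcup B_i}(|G|+|G^1|)\,dV\le C\nu .
\end{equation}
In particular it suffices to estimate $\|w\|_{L^1}$ on $\cS$. Note that $\mu$ has a
bounded density.

\emph{Step 1: the energy.} On $\cS$ let
\[
I=\int_\Om(-w)\big((dd^c\tG)^n-\mu\big).
\]
By Lemma \ref{sweep}, $\int(-w)\,d\lambda_i\le u(x_i)-G^i(x_i)+\eta+C\rho$. We also have
$\tG\le G^1$ outside $\bigcup B_i$ and $\tG\le0$ everywhere. Hence $I\le Y+C\eta$, where
\[
Y=\frac1N\sum_i(u-G^i)(x_i)+\int_\Om(G^1-u)\,d\mu .
\]
By independence $\bE Y=0$, and $\bE Y^2\le CN^2$. So the random variable $J=Y+C\eta$
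satisfies, by \eqref{negl},
\begin{equation}\label{energy}
I\le J\ \text{ on }\cS,\qquad \bE(1_{\cS}J)\le C\eta .
\end{equation}

\emph{Step 2: linearization.} Assume $\cS$. We claim that $w\in H^1_0(\Om)$ and
\begin{equation}\label{grad}
\|\nabla w\|_{L^2}^2\le CI,
\end{equation}
and that for every $\chi\in C^\infty(\bar\Om)$ vanishing on $\pom$,
\begin{equation}\label{lin}
\Big|n\int w\,dd^c\chi\wedge(dd^cu)^{n-1}\Big|
\le\Big|\int\chi\big((dd^c\tG)^n-\mu\big)\Big|+C\|\chi\|_{C^2}I .
\end{equation}

Suppose first that $w$ is smooth near $\pom$ and vanishes on $\pom$. Put
\[
T_j=(dd^c\tG)^j\wedge(dd^cu)^{n-1-j},\qquad
R_l=(dd^c\tG)^l\wedge(dd^cu)^{n-2-l}.
\]
Integration by parts gives
\[
I=\sum_{j=0}^{n-1}\int dw\wedge d^cw\wedge T_j,\qquad
\int\chi\big((dd^c\tG)^n-\mu\big)=\sum_{j=0}^{n-1}\int w\,dd^c\chi\wedge T_j .
\]
The first identity implies \eqref{grad}. Since $T_j-T_0=dd^cw\wedge\sum_{l<j}R_l$,
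\[
\int w\,dd^c\chi\wedge(T_j-T_0)=-\sum_{l<j}\int dw\wedge d^cw\wedge dd^c\chi\wedge R_l .
\]
As $\pm dd^c\chi\le C\|\chi\|_{C^2}\,dd^cu$, the right side is at most
$C\|\chi\|_{C^2}I$ in absolute value. This proves \eqref{lin}.

In general, by \eqref{bdry} we can choose $\Lambda$ with $\tG\ge u+\Lambda\varrho/2$. We
apply the above to $\tG_\tau=\max(\tG-\tau,\,u+\Lambda\varrho)$, where $\tau>0$. This
function equals $u+\Lambda\varrho$ near $\pom$, so its total mass is independent of
$\tau$. It equals $\tG-\tau$ on $\{\Lambda\varrho<-2\tau\}$, and
$|\tG_\tau-\tG|\le\tau$. Since $w$ and $\chi$ tend to zero at $\pom$, the quantity $I$
and the integrals in \eqref{lin} converge as $\tau\to0$. The claim follows, with
constants independent of $\Lambda$.

\emph{Step 3: duality.} Extend $w$ by zero, and let $w_h$ be its mollification at
scale $h$ by an even kernel. By \eqref{grad},
\[
\|w-w_h\|_{L^1}\le Ch\sqrt I\le C(\nu+I).
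\]
Moreover $\int_\Om|w_h|\,dV=\int wg\,dV$, where $g$ is the mollification of
$1_\Om\operatorname{sgn}w_h$. We have $\|g\|_{C^j}\le C_jh^{-j}$. Solve the linear
Dirichlet problem
\[
n\,dd^c\chi\wedge(dd^cu)^{n-1}=g\,dV\ \text{ in }\Om,\qquad\chi=0\ \text{ on }\pom .
\]
We may assume $\kappa<1$. The global Schauder and $L^2$ estimates
\cite[Theorems 6.6, 8.13]{GT} give
\[
\|\chi\|_{C^2}\le Ch^{-\kappa},\qquad\|\chi\|_{H^2}\le C,\qquad
\|\chi\|_{H^{n+1}}\le Ch^{1-n}.
\]
In \eqref{lin} we may replace $(dd^c\tG)^n$ by $\mu_N$, at the cost of an error
$C\rho h^{-\kappa}\le C\nu$. Extend $\chi$ to $\mathbb C^n$ with the same Sobolev bounds.
With
\[
m(\xi)=(1+|\xi|^2)^2(1+h^2|\xi|^2)^{n-1},
\]
its Fourier transform satisfies $\int|\hat\chi|^2m\,d\xi\le C$. Hence
\[
\Big|\int\chi\,d(\mu_N-\mu)\Big|\le CZ,\qquad
Z^2=\int_{\mathbb R^{2n}}\frac{|\hat\mu_N-\hat\mu|^2}m\,d\xi .
\]
By independence $\bE|\hat\mu_N-\hat\mu|^2\le N^{-1}=h^{2n}$. Since $n\ge2$, we have
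$\int m^{-1}d\xi\le Ch^{4-2n}\log N$. So $\bE Z\le C\nu\sqrt{\log N}$. Altogether,
\[
\|w\|_{L^1}\le C(\nu+Z+h^{-\kappa}J)\qquad\text{on }\cS .
\]
The upper bound in Theorem \ref{sharp} now follows from \eqref{negl} and \eqref{energy}.

\emph{Step 4: the lower bound.} Let $\ell=c_0h$, where $c_0$ is a small constant, and
suppose $x_i\in\Om_\ell$. Since $G$ has Lelong number $\nu$ at $x_i$, its average over
$B(x_i,\ell)$ exceeds its average over $B(x_i,\ell/2)$ by at least $\nu\log2$. For $u$
the difference is at most $C\ell^2\le\nu/4$. Hence
\[
\int_{B(x_i,\ell)}|G-u|\,dV\ge c\,\nu\ell^{2n}.
\]
If $c_0$ is small, then with probability at least $\frac12$ the point $x_i$ lies in
$\Om_\ell$ and has no other pole within distance $2\ell$. The balls $B(x_i,\ell)$ around
such poles are disjoint. Therefore $\bE\|G-u\|_{L^1}\ge cN\nu\ell^{2n}\ge c'\nu$. This
completes the proof. \qed

\section{Compact K\"ahler manifolds}

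Finally we prove Theorem \ref{kahler}. By scaling we may assume $V=1$. Let
$\mu=(\omega+dd^cu)^n$, and let $\nu$ and $\eps$ be as before.

Choose finitely many coordinate balls $U_j$, and smaller balls $U_j'\Subset U_j$ which
cover $X$, such that $\omega=dd^c\phi_j$ near $\bar U_j$. The $\mu$-measure of a ball is a
monotone function of its radius, so it is differentiable at almost every radius. We
may therefore assume that the $r$-neighbourhood of $\partial U_j$ has measure at most
$Cr$. Put $u_j=u+\phi_j$ and $M_j=\mu(U_j)$, and let $N_j$ be the number of points
$x_i$ in $U_j$.

We claim that, with probability at least $1-CN^{-A}$, there are psh functions $g_j$ on
$U_j$ such that
\begin{equation}\label{local}
|g_j-u_j-\nu\log d_N|\le C_1\eps\qquad\text{on }U_j' .
\end{equation}
If $M_j=0$, then almost surely $N_j=0$ and $d_N\ge c$ on $U_j'$, and we take $g_j=u_j$.

Suppose $M_j>0$. By Hoeffding's inequality, $|N_j-NM_j|\le C\sqrt{N\log N}$ with
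probability at least $1-N^{-A}$. In that case
$\nu_j:=(M_j/N_j)^{1/n}=\nu(1+O(\eps))$. Conditionally on the set of indices $i$ with
$x_i\in U_j$, these points are independent with law $M_j^{-1}\mu|_{U_j}$. Apply Theorem
\ref{main} to $M_j^{-1/n}u_j$ in $U_j$, and multiply the Green function by
$M_j^{1/n}\nu/\nu_j$. We obtain a psh function $g_j$ with
\[
|g_j-u_j-\nu\log d^{(j)}|\le C\eps,
\]
where $d^{(j)}$ is the Euclidean distance to the points in $U_j$. On $U_j'$ we have
$|\log d^{(j)}-\log d_N|\le C$. This proves \eqref{local}.

Fix $c_1>0$ and functions $\chi_j\in C_0^\infty(U_j')$ such that $0\le\chi_j\le c_1$,
$dd^c\chi_j\ge-\omega$, and $\max_j\chi_j=c_1$ everywhere on $X$. Put
$t=3C_1\eps/c_1$, which is less than $1$ for large $N$, and
\[
W_j=(1-t)(g_j-\phi_j)+t\chi_j\qquad\text{on }U_j' .
\]
Each $W_j$ is $\omega$-psh, and by \eqref{local},
\[
\big|W_j-(1-t)(u+\nu\log d_N)-t\chi_j\big|\le C_1\eps .
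\]
Near any point of $\partial U_j'$ we have $\chi_j=0$, and $\chi_k\ge\frac23c_1$ for some
$k$. So $W_j\le W_k$ there. It follows that
\[
W(z)=\max\{W_j(z):z\in U_j'\}
\]
is $\omega$-psh on $X$. It satisfies $|W-u-\lambda\log d_N|\le C\eps$ with
$\lambda=(1-t)\nu$.

The current $\pi^*(\omega+dd^cW)-\lambda\sum[E_i]$ is closed and positive, and has
locally bounded potentials. A class containing a closed positive current with zero
Lelong numbers is nef, by Demailly's regularization theorem \cite{D92}. Hence
$s(\omega;x_1,\dots,x_N)\ge\lambda$. \qed

\begin{thebibliography}{KLSS}

\bibitem[A]{A} A. D. Aleksandrov, Dirichlet's problem for the equation
$\mathrm{Det}\|z_{ij}\|=\varphi$, I, Vestnik Leningrad. Univ. 13 (1958), 5--24.

\bibitem[BT]{BT} E. Bedford and B. A. Taylor, A new capacity for plurisubharmonic
functions, Acta Math. 149 (1982), 1--40.

\bibitem[Be]{Be} R. J. Berman, K\"ahler-Einstein metrics, canonical random point
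processes and birational geometry, arXiv:1307.3634.

\bibitem[B]{B} Z. B\l{}ocki, Estimates for the complex Monge-Amp\`ere operator,
Bull. Polish Acad. Sci. Math. 41 (1993), 151--157.

\bibitem[BE]{BE} O. Bousquet and A. Elisseeff, Stability and generalization,
J. Mach. Learn. Res. 2 (2002), 499--526.

\bibitem[CKNS]{CKNS} L. Caffarelli, J. J. Kohn, L. Nirenberg and J. Spruck, The
Dirichlet problem for nonlinear second-order elliptic equations II, Comm. Pure Appl.
Math. 38 (1985), 209--252.

\bibitem[Ch]{Ch} M. Charabati, H\"older regularity for solutions to complex
Monge-Amp\`ere equations, Ann. Polon. Math. 113 (2015), 109--127.

\bibitem[D92]{D92} J.-P. Demailly, Regularization of closed positive currents and
intersection theory, J. Algebraic Geom. 1 (1992), 361--409.

\bibitem[D]{D} J.-P. Demailly, Complex analytic and differential geometry, online
book, 2012.

\bibitem[DN]{DN} T.-C. Dinh and V.-A. Nguy\^en, Characterization of Monge-Amp\`ere
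measures with H\"older continuous potentials, J. Funct. Anal. 266 (2014), 67--84.

\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, Elliptic partial differential
equations of second order, Springer, 2001.

\bibitem[GKZ]{GKZ} V. Guedj, S. Ko\l{}odziej and A. Zeriahi, H\"older continuous
solutions to Monge-Amp\`ere equations, Bull. Lond. Math. Soc. 40 (2008), 1070--1080.

\bibitem[KLSS]{KLSS} N. Kalinin, E. Lupercio, H. Serrano and M. Shkolnikov,
Many-point tropical relaxation and the Monge-Amp\`ere equation, arXiv:2607.25878.

\bibitem[K95]{K95} S. Ko\l{}odziej, The range of the complex Monge-Amp\`ere operator
II, Indiana Univ. Math. J. 44 (1995), 765--782.

\bibitem[K98]{K98} S. Ko\l{}odziej, The complex Monge-Amp\`ere equation, Acta Math.
180 (1998), 69--117.

\bibitem[Ku]{Ku} O. K\"uchle, Multiple point Seshadri constants and the dimension of
adjoint linear series, Ann. Inst. Fourier 46 (1996), 63--71.

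\bibitem[L]{L} P. Lelong, Fonction de Green pluricomplexe et lemmes de Schwarz dans
les espaces de Banach, J. Math. Pures Appl. 68 (1989), 319--347.

\bibitem[N]{N} S. Nivoche, Proof of a conjecture of Zahariuta concerning a problem of
Kolmogorov on the $\epsilon$-entropy, Invent. Math. 158 (2004), 413--450.

\bibitem[O1]{O1} OpenAI, Maximal Seshadri constants on arbitrary polarized surfaces,
preprint, 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, Maximal multipoint Seshadri constants in higher dimensions,
preprint, 2026, github.com/openai/math.

\bibitem[P]{P} E. A. Poletsky, Approximation of plurisubharmonic functions by
multipole Green functions, Trans. Amer. Math. Soc. 355 (2003), 1579--1591.

\bibitem[R]{R} R. Richberg, Stetige streng pseudokonvexe Funktionen, Math. Ann. 175
(1968), 257--286.

\bibitem[W]{W} J. B. Walsh, Continuity of envelopes of plurisubharmonic functions,
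J. Math. Mech. 18 (1968), 143--148.

\bibitem[WWZ]{WWZ} J. Wang, X.-J. Wang and B. Zhou, A priori estimate for the complex
Monge-Amp\`ere equation, arXiv preprint, 2020.

\end{thebibliography}

\end{document}
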